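\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\COP}{\operatorname{COP}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\qp}{\mathrm{qp}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\be}{\mathbf{e}}

\title{Hardness of Approximating the Stability Number via a Recursive Inequality for Gowers Norms: The Exponent $1/2$ and Copositivity Certificates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $\varepsilon>0$, neither the stability number nor the chromatic number of an $n$-vertex graph can be approximated in polynomial time within a factor $n/2^{(\log n)^{1/2+\varepsilon}}$, unless NP has randomized quasi-polynomial algorithms. This lowers the exponent $3/4$ of Khot and Ponnuswami (2006) to $1/2$, the value in Tulsiani's lower bound for the sum-of-squares hierarchy. The same factor limits every system of short certificates for the copositive formulation of $\alpha(G)$, unless unsatisfiability has quasi-polynomial proofs. The main tool is a recursive inequality for Gowers norms over $\F_p$, which has polynomial loss and needs no inverse theorem.
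\end{abstract}

\section{Introduction}

Let $\COP_n$ be the cone of \emph{copositive} matrices, that is, of the real symmetric $n\times n$ matrices $M$ with $x^{\mathsf T}Mx\ge0$ whenever $x\ge0$. Building on a theorem of Motzkin and Straus~\cite{MS}, de Klerk and Pasechnik~\cite{dKP} wrote the stability number of an $n$-vertex graph $G$ as
\begin{equation}\label{eq:cop}
\alpha(G)=\min\{\,t:\ t(I+A_G)-J\in\COP_n\,\},
\end{equation}
where $A_G$ is the adjacency matrix and $J$ is the all-ones matrix. Every sufficient condition for copositivity thus gives an upper bound on $\alpha(G)$. Following Parrilo~\cite{Par}, they used the condition that
\[
\Big(\sum_{i}x_i^2\Big)^r\sum_{i,j}M_{ij}x_i^2x_j^2
\]
is a sum of squares. The resulting bound $\vartheta^{(r)}(G)$ is the value of a semidefinite program of size $n^{O(r+1)}$. They conjectured that it is exact for $r=\alpha(G)-1$, and Baek and Vargas~\cite{BV} recently proved this by means of an explicit identity.

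A certificate of that degree is in general exponentially long, and the hierarchy was proposed as a method of \emph{approximation}. This paper addresses the question that remains: how close to $\alpha(G)$ can one get with an efficient algorithm, or with a short certificate of any kind?

\subsection{The stability number and hardness of approximation}

Logarithms are in base $2$. We write $\qp$ for the quasi-polynomial time bounds $2^{(\log N)^{O(1)}}$ in the input size $N$, and $\chi(G)$ for the chromatic number.

The ratio $n$ is trivial to achieve, and Feige~\cite{F04} achieved $O(n(\log\log n)^2/(\log n)^3)$. See Lovett~\cite{Lov} for a recent approach through additive combinatorics. On the negative side, the connection with probabilistically checkable proofs~\cite{FGLSS} led to H\aa stad's theorem~\cite{H99} that the ratio $n^{1-\varepsilon}$ is out of reach. Feige and Kilian~\cite{FK} extended this to $\chi(G)$, and Zuckerman~\cite{Z07} derandomized both results. The problem then became to determine how much can be saved over the trivial ratio. After work of Engebretsen and Holmerin~\cite{EH}, Khot~\cite{K01} ruled out the ratio
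\[
n\big/2^{(\log n)^{\gamma}}
\]
for some $\gamma<1$. Khot and Ponnuswami~\cite{KP} ruled it out for every $\gamma>3/4$, for both $\alpha$ and $\chi$, assuming $\mathrm{NP}\not\subseteq\mathrm{BPTIME}(\qp)$. To our knowledge this has not been improved since 2006.

Semidefinite programming has long suggested $\gamma=1/2$ as the goal. Feige~\cite{F97} found graphs on which the Lov\'asz number exceeds $\alpha(G)$ by a factor $n/2^{O(\sqrt{\log n})}$. Tulsiani~\cite{Tul} obtained the factor $n/2^{O(\sqrt{\log n\log\log n})}$ for Lasserre's hierarchy, and this carries over to $\vartheta^{(r)}$ by the comparison of Gvozdenovi\'c and Laurent~\cite{GL}. We show that the exponent $1/2$ is a barrier for all efficient methods. Put
\[
L_\varepsilon(n)=2^{(\log n)^{1/2+\varepsilon}}.
\]

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a randomized quasi-polynomial time algorithm that maps a 3-CNF formula $\varphi$ of size $N$ to a graph $G$ on $n\ge N$ vertices, with the following properties.
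\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\varphi$ is satisfiable, then always $\chi(G)\le L_\varepsilon(n)$, and hence $\alpha(G)\ge n/L_\varepsilon(n)$.
\item If $\varphi$ is unsatisfiable, then $\alpha(G)\le L_\varepsilon(n)$ with probability at least $9/10$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:approx}
Let $\varepsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(\qp)$, no randomized quasi-polynomial time algorithm approximates $\alpha(G)$, or $\chi(G)$, within a factor $n/L_\varepsilon(n)$. For deterministic algorithms it suffices to assume $\mathrm{NP}\not\subseteq\mathrm{ZPTIME}(\qp)$.
\end{corollary}

\paragraph{Certificates of copositivity}
Since (i) holds without error, the theorem also applies to certificates that may be hard to find. A \emph{certificate system} is an algorithm that receives a rational symmetric matrix $M$ and a string (the certificate), runs in time quasi-polynomial in the size of $M$, and accepts only if $M$ is copositive. For example, it may verify rational sum-of-squares identities of polylogarithmic degree and quasi-polynomial bit size, for any of the hierarchies considered in~\cite{BV}.

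\begin{corollary}\label{cor:cert}
Fix a certificate system and $\varepsilon>0$. Unless $\mathrm{coNP}\subseteq\mathrm{NTIME}(\qp)$, there are infinitely many graphs $G$ with $\alpha(G)\le L_\varepsilon(n)$ such that $t(I+A_G)-J$ has no certificate for any integer $t<n/L_\varepsilon(n)$.
\end{corollary}

\subsection{Linear tests and Gowers norms}

Consider a test that an honest proof passes with probability $2^{-f}$, while for an unsatisfiable formula no proof passes with probability above $2^{-K}$. Repeating the test $K$ times and sampling~\cite{Z96} gives a graph with $\log n=K^2$. The loss against the ratio $n$ is about $2^{fK}$ times the length of the proof. For the exponent $1/2$ we therefore need $f\le K^{\varepsilon}$ together with proofs of length $2^{K^{1+\varepsilon}}$.

Each requirement can be met separately. The graph test of Samorodnitsky and Trevisan~\cite{ST00,HW} works with the short Hadamard code, as in~\cite{K01,KP}, but has $f\approx\sqrt K$. Tests with much smaller $f$ are known~\cite{ST09,Chan}, but they use the long code, whose length is prohibitive here. The obstacle to combining the two was identified in~\cite{ST09}. With the Hadamard code, a hypergraph test only shows that the proof has a large Gowers norm, and polynomials of low degree pass it too often.

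We allow such polynomials to pass, and we decode them. Over $\F_2$ this is impossible for our test (Remark~\ref{rem:two}). Over a suitable field $\F_p$, however, one can use a root of unity. If $P$ has degree $k$ and $\zeta^k=1\ne\zeta$, then
\[
y\longmapsto P(y)-P(x+\zeta y)
\]
has degree less than $k$. An ordinary derivative also lowers the degree, but it erases the right-hand sides of the linear equations that $P$ is meant to encode. The operation above only multiplies them by $1-\zeta$. Theorem~\ref{thm:gowers} shows that it lowers the order of a large Gowers norm for \emph{arbitrary} functions, with polynomial loss. This is the main new ingredient.

Several other ingredients are borrowed. Applying additive combinatorics to the frequencies of derivatives goes back to Gowers~\cite{Gow}, and degree lowering without inverse theorems was introduced, in a different form, by Peluse~\cite{Pel}. Hiding a few coordinates inside a uniformly random query is in the spirit of the covering property used by Khot, Minzer and Safra~\cite{KMS}. Our linear systems come from H\aa stad's test~\cite{H01}, amplified by products as in~\cite{ABSS,KP}. We treat $\chi(G)$ by randomizing the honest proof, as in~\cite{FK,KP}.

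Section~\ref{sec:gowers} proves the inequality, and Section~\ref{sec:graphs} constructs the graphs.

\paragraph{Disclosure}
This paper was produced by an AI system, with~\cite{BV} as its starting point. The proofs have not been checked by a human referee or by a proof assistant.

\section{Gowers norms and a recursive inequality}\label{sec:gowers}

\subsection{Notation and main theorem}

Fix an integer $D\ge3$ and a prime $p\equiv1\pmod{D!}$, which exists by Dirichlet's theorem. The letter $C$ denotes a constant, at least $1$, that depends only on $D$ and $p$ and may change from line to line.

Let $V=\F_p^d$ and $e(t)=\exp(2\pi it/p)$. Averages are uniform unless stated otherwise. We call $f:V\to\mathbb C$ \emph{bounded} if $|f|\le1$, and we set
\[
\widehat f(\xi)=\E_y f(y)e(-\xi\cdot y),\qquad
\partial_hf(y)=f(y+h)\overline{f(y)},\qquad
\|f\|_{U^k}^{2^k}=\E_{y,h_1,\dots,h_k}\partial_{h_1}\cdots\partial_{h_k}f(y).
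\]
We use two standard facts about a bounded function $f$ (see~\cite[Chapter~11]{TV}). First,
\begin{equation}\label{eq:U2}
\|f\|_{U^2}^4=\sum_\xi|\widehat f(\xi)|^4\le\max_\xi|\widehat f(\xi)|.
\end{equation}
Second, if $g_1,\dots,g_D$ are bounded functions on $V^D$ and $g_i$ does not depend on the $i$-th argument, then $D$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:vN}
\Big|\E_{z\in V^D}f(z_1+\dots+z_D)\prod_{i=1}^Dg_i(z)\Big|\le\|f\|_{U^D}.
\end{equation}

For each $2\le k\le D-1$, choose $\zeta_k\in\F_p$ with $\zeta_k^k=1$ and $\zeta_k\ne1$. This is possible because $k$ divides $p-1$. For $x\in V$ and $\bx=(x_2,\dots,x_{D-1})\in V^{D-2}$, define
\[
R_{k,x}f(y)=f(y)\,\overline{f(x+\zeta_ky)},\qquad
R_{\bx}=R_{2,x_2}\cdots R_{D-1,x_{D-1}},\qquad
\kappa=\prod_{k=2}^{D-1}(1-\zeta_k)\ne0.
\]

\begin{theorem}\label{thm:gowers}
Every bounded function $f:V\to\mathbb C$ satisfies
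\[
\E_{\bx}\ \max_\xi\big|\widehat{R_{\bx}f}(\xi)\big|\ \ge\ \big(\|f\|_{U^D}/2\big)^C.
\]
Moreover, suppose that $h\in V$ and $b\in\F_p$ satisfy $f(y+h)=e(b)f(y)$ for all $y$. Then $\xi\cdot h=\kappa b$ whenever $\widehat{R_{\bx}f}(\xi)\ne0$.
\end{theorem}

Note that $C$ does not depend on the dimension of $V$. The maps $\delta\mapsto(\delta/2)^C$ are increasing and convex on $[0,1]$, and the composition of two of them is bounded below by a third. We use these facts together with Jensen's inequality without further comment.

\subsection{Proof of Theorem \ref{thm:gowers}}

A function on a finite abelian group is \emph{positive definite} if it is a nonnegative combination of characters. This property is preserved by averages, by products, and by composition with automorphisms. If $\psi_1,\dots,\psi_r$ are positive definite, then for all shifts $w_1,\dots,w_r$,
\begin{equation}\label{eq:shift}
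\Big|\sum_z\prod_i\psi_i(z+w_i)\Big|\le\sum_z\prod_i\psi_i(z).
\end{equation}
Indeed, after expanding in characters, the right-hand side is a sum of nonnegative terms, and the shifts only multiply these terms by phases.

We also need two classical results on finite subsets of an abelian group~\cite[Chapters~2 and~6]{TV}. Here $jB$ is the $j$-fold sumset.
\begin{itemize}
\item \emph{Balog--Szemer\'edi--Gowers.} If $z_1+z_2=z_3+z_4$ has at least $\rho|S|^3$ solutions in $S$, where $0<\rho\le1/2$, then some $B\subseteq S$ has $|B|\ge|S|/L$ and $|B+B|\le L|B|$, with $L=\rho^{-O(1)}$.
\item \emph{Pl\"unnecke--Ruzsa.} If $|B+B|\le L|B|$, then $|jB-B|\le L^{j+1}|B|$.
\end{itemize}

The first lemma says that a concentrated positive definite function overlaps with all of its dilates at once.

\begin{lemma}\label{lem:dilates}
Let $v=|V|$, and let $\psi:V\times V\to[0,1]$ be positive definite with $\sum_z\psi(z)\le v$. Put $\delta=\frac1v\sum_z\psi(z)^2$. Then
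\[
\frac1v\sum_z\ \prod_{\lambda\in\F_p^\times}\psi(\lambda z)^2\ \ge\ (\delta/2)^C.
\]
\end{lemma}

\begin{proof}
We may assume $0<\delta\le1$. Let $a_\xi\ge0$ be the coefficients of $\psi$ in the basis of characters. Then $\sum a_\xi=\psi(0)\le1$, and $\sum a_\xi^2=\delta/v$ by Parseval's identity. H\"older's inequality gives $(\sum a_\xi^2)^3\le(\sum a_\xi)^2\sum a_\xi^4$. Hence
\[
\sum_{z_1+z_2=z_3+z_4}\psi(z_1)\psi(z_2)\psi(z_3)\psi(z_4)=v^6\sum_\xi a_\xi^4\ \ge\ \delta^3v^3.
\]
Let $\theta=\delta^3/8$ and $S=\{z:\psi(z)\ge\theta\}$. The quadruples with an entry outside $S$ contribute at most $4\theta v^3$. So at least $\delta^3v^3/2$ of the quadruples lie in $S$, and in particular $|S|\ge\delta v/2$. Since $|S|\le v/\theta$, the number of these quadruples is at least $(\delta/2)^{12}|S|^3$. We obtain $B\subseteq S$ with
\[
|B|\ge|S|/L,\qquad |B+B|\le L|B|,\qquad L=(2/\delta)^{O(1)}.
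\]

Let $\lambda\in\F_p^\times$ and $B'\subseteq B$. The dilate $\{\lambda^{-1}b:b\in B\}$ lies in $jB$ for some $1\le j\le p-1$. Thus the $|B||B'|$ differences $\lambda^{-1}b-z$, with $b\in B$ and $z\in B'$, take at most $L^p|B|$ values. If $w_\lambda$ is the most frequent value, then at least $L^{-p}|B'|$ elements $z\in B'$ satisfy $\lambda(z+w_\lambda)\in B$.

Applying this to each $\lambda$ in turn, we find at least $L^{-p^2}|B|$ elements $z$ such that $\lambda(z+w_\lambda)\in S$ for all $\lambda$. The functions $z\mapsto\psi(\lambda z)^2$ are positive definite, so~\eqref{eq:shift} yields
\[
\sum_z\prod_\lambda\psi(\lambda z)^2\ \ge\ \sum_z\prod_\lambda\psi\big(\lambda(z+w_\lambda)\big)^2\ \ge\ \theta^{2p}L^{-p^2-1}\,\frac{\delta v}2.\qedhere
\]
\end{proof}

We can now prove one step of the recursion.

\begin{lemma}\label{lem:step}
For every bounded $f$ and every $2\le k\le D-1$,
\[
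\E_x\|R_{k,x}f\|_{U^k}^{2^k}\ \ge\ \big(\|f\|_{U^{k+1}}/2\big)^C.
\]
\end{lemma}

\begin{proof}
Write $\zeta=\zeta_k$, $h=(h_1,\dots,h_k)$ and $h'=(h_2,\dots,h_k)$. Define
\[
\Gamma(h)=\E_y\partial_{h_1}\cdots\partial_{h_k}f(y),\qquad
\mu(\xi,h')=\big|\big(\partial_{h_2}\cdots\partial_{h_k}f\big)^{\wedge}(\xi)\big|^2.
\]
Then $\mu\ge0$, $\sum_\xi\mu(\xi,h')\le1$, and
\begin{equation}\label{eq:Gamma}
\Gamma(h_1,h')=\sum_\xi\mu(\xi,h')\,e(\xi\cdot h_1).
\end{equation}
For a function $\nu(\xi,h')$, put $\mathcal E(\nu)=\E_{h'}\sum_\xi\nu(\xi,h')^2$. By Parseval's identity,
\begin{equation}\label{eq:start}
\|f\|_{U^{k+1}}^{2^{k+1}}=\E_h|\Gamma(h)|^2=\mathcal E(\mu).
\end{equation}
When $x$ and $y$ are independent and uniform, so are $y$ and $x+\zeta y$. Together with~\eqref{eq:Gamma}, this gives
\begin{equation}\label{eq:goal}
\E_x\|R_{k,x}f\|_{U^k}^{2^k}=\E_h\Gamma(h)\overline{\Gamma(\zeta h)}
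=\E_{h'}\sum_\xi\mu(\xi,h')\,\mu(\zeta^{-1}\xi,\zeta h').
\end{equation}
We bound the last expression by constructing a large function below $\mu$ that is invariant under $(\xi,h')\mapsto(\zeta^{-1}\xi,\zeta h')$.

Call $\nu(\xi,h')$ \emph{admissible} if $0\le\nu\le\mu$ and if, for each $2\le i\le k$, it is a positive definite function of the pair $(\xi,h_i)$ whenever the other $h_j$ are fixed. The function $\mu$ is admissible. Indeed, $\Gamma$ is symmetric in its arguments, so by~\eqref{eq:Gamma} it is positive definite in $h_i$. Therefore
\[
\mu(\xi,h')=\E_{h_1}\Gamma(h_1,h')\,e(-\xi\cdot h_1)
\]
is an average of positive definite functions of $(\xi,h_i)$.

For $\lambda\in\F_p^\times$, let $T_i^\lambda$ be the map that multiplies both $\xi$ and $h_i$ by $\lambda$. Define
\[
\mu_1=\mu,\qquad \mu_i=\prod_{\lambda\in\F_p^\times}\mu_{i-1}\circ T_i^\lambda\quad(2\le i\le k).
\]
All factors take values in $[0,1]$, and the factor with $\lambda=1$ is $\mu_{i-1}$. Each factor is positive definite in every pair $(\xi,h_j)$. By induction, every $\mu_i$ is admissible.

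Now fix the $h_j$ with $j\ne i$, and apply Lemma~\ref{lem:dilates} to $\mu_{i-1}$ as a function of $(\xi,h_i)$. Averaging over the fixed variables gives $\mathcal E(\mu_i)\ge(\mathcal E(\mu_{i-1})/2)^C$. By~\eqref{eq:start},
\[
\mathcal E(\mu_k)\ge\big(\|f\|_{U^{k+1}}/2\big)^C.
\]
The maps $T_i^\lambda$ commute, so $\mu_k$ is invariant under all of them. Since $\zeta^k=1$,
\[
T_2^\zeta\cdots T_k^\zeta(\xi,h')=(\zeta^{k-1}\xi,\zeta h')=(\zeta^{-1}\xi,\zeta h').
\]
Hence both factors on the right of~\eqref{eq:goal} are at least $\mu_k(\xi,h')$, and~\eqref{eq:goal} is at least $\mathcal E(\mu_k)$.
\end{proof}

It remains to iterate.

\begin{proof}[Proof of Theorem~\ref{thm:gowers}]
Let $f_D=f$ and $f_k=R_{k,x_k}f_{k+1}$, so that $f_2=R_{\bx}f$. These functions are bounded, and their Gowers norms are at most $1$. By Lemma~\ref{lem:step},
\[
\E_{\bx}\|f_k\|_{U^k}\ \ge\ \E_{\bx}\|f_k\|_{U^k}^{2^k}\ \ge\ \Big(\tfrac12\E_{\bx}\|f_{k+1}\|_{U^{k+1}}\Big)^C
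\qquad(2\le k\le D-1).
\]
Thus $\E_{\bx}\|f_2\|_{U^2}^4\ge(\|f\|_{U^D}/2)^C$, and~\eqref{eq:U2} gives the inequality.

If $g(y+h)=e(b)g(y)$ for all $y$, then $g(y+\zeta_kh)=e(\zeta_kb)g(y)$, and so
\[
R_{k,x}g(y+h)=e\big((1-\zeta_k)b\big)R_{k,x}g(y).
\]
Under the hypothesis of the second assertion we therefore have $f_2(y+h)=e(\kappa b)f_2(y)$. Taking Fourier coefficients gives $e(\xi\cdot h)\widehat{f_2}(\xi)=e(\kappa b)\widehat{f_2}(\xi)$, as required.
\end{proof}

\section{Hard graphs for the stability number}\label{sec:graphs}

We keep $D$ and $p$ fixed, and we rely on two results from complexity theory.

\begin{itemize}
\item \emph{Label cover}~\cite{AS,ALMSS,Raz}. For every $\rho>0$ there are an integer $R$ and a polynomial-time map from 3-CNF formulas to bipartite graphs with a function $\pi_{uv}:[R]\to[R]$ on each edge $uv$. A labeling of the vertices by $[R]$ satisfies $uv$ if $\pi_{uv}$ maps the label of $v$ to the label of $u$. If the formula is satisfiable, some labeling satisfies all edges. Otherwise no labeling satisfies more than a fraction $\rho$ of them.
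\item \emph{Parallel repetition}~\cite{Raz,Hol}. If a two-player game has answer sets of size at most $a$ and value at most $1-\eta$, then its $j$-fold parallel repetition has value at most $\exp(-c_a\eta^3j)$, where $0<c_a\le1$ depends only on $a$.
\end{itemize}

\subsection{Linear systems}

A \emph{system} is a list of affine equations over $\F_p$, with repetitions allowed. It is \emph{$\delta$-covered} if there is a probability distribution on assignments under which each single equation is violated with probability at most $\delta$. It is \emph{$\eta$-unsatisfiable} if every assignment violates at least a fraction $\eta$ of the equations.

The next lemma is H\aa stad's theorem~\cite{H01} with a stronger conclusion in the satisfiable case. We include the proof, which is his apart from an extra index in the labels.

\begin{lemma}\label{lem:hastad}
For every rational $0<\delta<1$ there is a polynomial-time map from 3-CNF formulas $\varphi$ to systems with at most three variables per equation. The system is $\delta$-covered if $\varphi$ is satisfiable, and $\frac12$-unsatisfiable otherwise.
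\end{lemma}

\begin{proof}
Let $\theta=\delta/2$, and take a label cover instance with $\rho<\theta/64$. Choose $r$ with $R\exp(-\theta r/3)\le1/12$. Put $\Omega=[R]\times[r]$, and extend the projections by $\pi_{uv}(a,i)=(\pi_{uv}(a),i)$.

For each vertex $u$ and each $g\in\F_p^\Omega$ with $g(1,1)=0$, introduce a variable $X_u(g)$. Extend the notation to all $g$ by the rule $X_u(g+t\mathbf 1)=X_u(g)+t$, where $\mathbf 1$ is the constant function.

Choose an edge $uv$ and $g,g'\in\F_p^\Omega$ uniformly. Choose $\nu\in\F_p^\Omega$ with independent entries, each equal to $0$ with probability $1-\theta$ and uniform otherwise. Form the equation
\[
X_v(g'+g\circ\pi_{uv}+\nu)-X_v(g')-X_u(g)=0.
\]
Discard it if some row $\nu(a,\cdot)$ has more than $\delta r$ nonzero entries. By the Chernoff bound this has probability at most $1/12$. The system lists the remaining equations with multiplicities proportional to their probabilities. Its size is linear in the number of edges.

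Suppose that a labeling $(a_u)$ satisfies all edges. Choose $i\in[r]$ uniformly, and set $X_u(g)=g(a_u,i)$ for all $u$ and $g$. An equation is violated only if $\nu(a_v,i)\ne0$, which has probability at most $\delta$.

Conversely, suppose that an assignment satisfies more than half of the system. It then satisfies the random equation, before discarding, with probability at least $11/24\ge1/p+1/8$. Hence there is $\beta\in\F_p^\times$ such that the functions $f_u=e(\beta X_u)$ satisfy
\[
\frac18\le\Big|\E f_v(g'+g\circ\pi_{uv}+\nu)\overline{f_v(g')f_u(g)}\Big|
=\Big|\E_{uv}\sum_\xi|\widehat{f_v}(\xi)|^2\,\overline{\widehat{f_u}(\pi_{uv}\xi)}\,(1-\theta)^{|\xi|}\Big|.
\]
Here $|\xi|$ is the size of the support of $\xi$, and $\pi_{uv}\xi$ is obtained by summing $\xi$ over the fibers of $\pi_{uv}$. The entries of any frequency with a nonzero coefficient sum to $\beta$, so such frequencies are nonzero.

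Let each vertex $u$ choose $\xi$ with probability $|\widehat{f_u}(\xi)|^2$, choose a uniform element $(a,i)$ of its support, and take the label $a$. Every element of the support of $\pi_{uv}\xi$ has a preimage in the support of $\xi$. So the expected fraction of satisfied edges is at least
\[
\E_{uv}\sum_{\xi\ne0}\frac{|\widehat{f_v}(\xi)|^2\,|\widehat{f_u}(\pi_{uv}\xi)|^2}{|\xi|}\ \ge\ \frac{\theta}{64},
\]
by the Cauchy--Schwarz inequality and $1/|\xi|\ge\theta(1-\theta)^{2|\xi|}$. This exceeds $\rho$, so $\varphi$ is satisfiable.
\end{proof}

Tensor powers now make the covering error much smaller than the unsatisfiability.

\begin{proposition}\label{prop:systems}
Fix a rational $0<\delta<1$. Given a 3-CNF formula $\varphi$ of size $N\ge2$ and an integer $\ell\ge1$, one can construct in time $N^{O(\ell)}$ a system in which every equation has exactly three distinct variables with nonzero coefficients. The system is $\delta^\ell$-covered if $\varphi$ is satisfiable, and $16^{-\ell}$-unsatisfiable otherwise.
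\end{proposition}

\begin{proof}
Homogenize the system of Lemma~\ref{lem:hastad} with a coordinate $X_0=1$. Its equations become linear forms $B_1,\dots,B_{M_0}$ with at most four terms each. Consider the equations
\[
(B_{j_1}\otimes\dots\otimes B_{j_\ell})(Z)=0,\qquad j_1,\dots,j_\ell\in[M_0],
\]
in the entries of a tensor $Z$ of order $\ell$ with $Z_{0\cdots0}=1$. Each has at most $4^\ell$ terms.

If $\varphi$ is satisfiable, let $Z$ be the tensor product of $\ell$ independent random assignments. An equation is violated only if all of its factors are, which has probability at most $\delta^\ell$.

If $\varphi$ is unsatisfiable, we claim that every $Z$ with $Z_{0\cdots0}\ne0$ violates at least a fraction $2^{-\ell}$ of the equations. The vector $(Z_{i0\cdots0})_i$ is a nonzero multiple of an assignment, so at least half of the forms $B_{j_1}$ are nonzero on it. For each such $j_1$, applying $B_{j_1}$ to the first index of $Z$ gives a tensor of order $\ell-1$ with a nonzero entry at $0\cdots0$. The claim follows by induction.

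Finally, let $w=4^\ell+2$, and write each equation as $\sum_{i=1}^wc_iZ_i=b$ with all $c_i\ne0$ and with variables $Z_i$ that need not be distinct. To do so, pad it with at least two terms in a dummy variable whose coefficients sum to zero, which is possible as $p\ge3$. Replace it by the $w$ equations
\[
c_iZ_i+Y_i-Y_{i-1}=b_i\qquad(i\in\mathbb Z/w\mathbb Z),
\]
where the $Y_i$ are new variables, $b_1=b$, and the other $b_i$ are zero. These can be solved for the $Y_i$ exactly when the original equation holds. Hence the covering property is preserved, and the violated fraction in the unsatisfiable case is at least $2^{-\ell}/w\ge16^{-\ell}$.
\end{proof}

\subsection{Tables and their Gowers norms}

Consider a system of $M$ equations of the kind just constructed. Its equation $q$ reads
\[
a_q\cdot\big(X_{v(q,1)},X_{v(q,2)},X_{v(q,3)}\big)=b_q,\qquad a_q\in(\F_p^\times)^3.
\]
For an assignment $w$, let $w_q\in\F_p^3$ be its restriction to these three variables.

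Call a vector of $\F_p^3$ \emph{axial} if it has the form $\lambda\be_i$, where $\lambda\in\F_p$ and $\be_i$ is a unit vector. As $a_q$ has three nonzero entries, each coset of the line $\F_pa_q$ contains at most one axial vector. Represent a coset by its axial vector if it has one, and otherwise by its vector with first entry $0$. Every $y\in\F_p^3$ can then be written uniquely as
\[
y=r_q(y)+\tau_q(y)\,a_q,
\]
with $r_q(y)$ a representative and $\tau_q(y)\in\F_p$. We give $y$ a \emph{name} $\sigma_q(y)$. If $r_q(y)=\lambda\be_i$, the name is the linear form $\lambda X_{v(q,i)}$, which may be shared by many equations. Otherwise the name is the pair $(q,r_q(y))$. The set $\mathcal N$ of all names has at most $p^3M$ elements.

Fix $m\ge1$ and let $V=(\F_p^3)^m$. A \emph{table} is a function $F:\mathcal N^m\to\F_p$. For a tuple $Q=(q_1,\dots,q_m)$ of equations and $y=(y_1,\dots,y_m)\in V$, set
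\[
F_Q(y)=F\big(\sigma_{q_1}(y_1),\dots,\sigma_{q_m}(y_m)\big)+\sum_{j=1}^m\tau_{q_j}(y_j)\,b_{q_j}.
\]
The following properties are immediate from the definitions.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item Adding $a_{q_j}$ to the block $y_j$ adds $b_{q_j}$ to $F_Q(y)$.
\item If $y_j=\lambda\be_i$, then $F_Q(y)$ depends on $(q_j,y_j)$ only through $\lambda$ and the variable $v(q_j,i)$.
\item For each assignment $w$ there is a table $F^w$ such that $F^w_Q(y)=\sum_jy_j\cdot w_{q_j}$ whenever $w$ satisfies all equations of $Q$. It evaluates each name $\sigma_q(y)$ as $r_q(y)\cdot w_q$ and adds the results.
\end{enumerate}

Thus a good assignment gives a table that is linear for most $Q$. In contrast, for an unsatisfiable system every table has exponentially small Gowers norm on average.

\begin{proposition}\label{prop:uniform}
There is $c>0$, depending only on $D$ and $p$, such that the following holds. If the system is $\eta$-unsatisfiable, then for every $m$, every table $F$ and every $\beta\in\F_p^\times$,
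\[
\E_Q\big\|e(\beta F_Q)\big\|_{U^D}\le2\exp(-c\,\eta^3m).
\]
\end{proposition}

\begin{proof}
For $\bx\in V^{D-2}$, let $f_{Q,\bx}=R_{\bx}\,e(\beta F_Q)$. This function has modulus $1$. Fix a frequency $\xi=\xi(Q,\bx)\in V$ at which its Fourier transform has the largest modulus, and put
\[
\Delta=\E_{Q,\bx}\big|\widehat{f_{Q,\bx}}(\xi)\big|.
\]
Theorem~\ref{thm:gowers} and (T1) give
\begin{equation}\label{eq:Delta}
\Delta\ge\Big(\tfrac12\E_Q\|e(\beta F_Q)\|_{U^D}\Big)^C
\qquad\text{and}\qquad
\xi_j\cdot a_{q_j}=\kappa\beta\,b_{q_j}\quad(j\in[m]).
\end{equation}
So $(\kappa\beta)^{-1}\xi_j$ is a solution of $q_j$. We bound $\Delta$ by using these solutions in a game.

\smallskip
\noindent\textit{The game.}
A referee chooses a uniform equation $q$ and a uniform $i\in[3]$. The first player receives $q$ and returns values for its three variables. The second receives the variable $v(q,i)$ and returns a value for it. They win if the first answer satisfies $q$ and agrees with the second. A strategy of the second player is an assignment, so the value is at most $1-\eta/3$. The $j$-fold repetition therefore has value at most $\exp(-c_1\eta^3j)$, where $0<c_1\le1$ depends only on $p$.

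\smallskip
\noindent\textit{Hiding coordinates.}
Let $\bx$ and $y\in V$ be uniform and independent of $Q$. Write $\bx_j$ for the tuple formed by the $j$-th blocks of $x_2,\dots,x_{D-1}$. Then $(\bx_j,y_j)$ is uniform on a set of size $1/\gamma$, where $\gamma=p^{-3(D-1)}$.

Let $P_1$ be the distribution of $(0,\lambda\be_i)$ for uniform $\lambda\in\F_p$ and $i\in[3]$. Since $\gamma P_1$ is pointwise at most the uniform distribution, the latter equals $\gamma P_1+(1-\gamma)P_0$ for some distribution $P_0$. We may therefore generate $(\bx,y)$ as follows. Put each $j$ in a set $H$ independently with probability $\gamma$. For $j\in H$, let $\bx_j=0$ and $y_j=\lambda_j\be_{i_j}$, with $\lambda_j$ and $i_j$ uniform. For $j\notin H$, draw $(\bx_j,y_j)$ from $P_0$. Let
\[
O=\big(H,\ (q_j,\bx_j,y_j)_{j\notin H}\big).
\]
Given $O$, the pairs $(q_j,i_j)$ with $j\in H$ are distributed as the questions of the $|H|$-fold repeated game.

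Given $O$ and these pairs, regard $f_{Q,\bx}(y)$ as a function $g$ of $\lambda=(\lambda_j)_{j\in H}$, and let $\xi^H=(\xi_{j,i_j})_{j\in H}$. We have
\[
\widehat{f_{Q,\bx}}(\xi)=\E\big[f_{Q,\bx}(y)\,e(-\xi\cdot y)\ \big|\ Q,\bx\big].
\]
If we condition further on everything except $\lambda$, the expectation becomes $\widehat g(\xi^H)$ times a phase. Consequently,
\begin{equation}\label{eq:restrict}
\Delta^2\le\big(\E|\widehat g(\xi^H)|\big)^2\le\E|\widehat g(\xi^H)|^2.
\end{equation}

\smallskip
\noindent\textit{The strategies.}
By the definition of $R_{\bx}$, the value $f_{Q,\bx}(y)$ is a product of factors $e(\pm\beta F_Q(x'+\zeta'y))$, where each $x'$ is a fixed linear combination of $x_2,\dots,x_{D-1}$ and each $\zeta'$ is a fixed scalar. For $j\in H$, the $j$-th block of $x'+\zeta'y$ is the axial vector $\zeta'\lambda_j\be_{i_j}$. By (T2), the function $g$ is determined by $O$ and the variables $v(q_j,i_j)$, $j\in H$.

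Now fix $O$ and play the $|H|$-fold repeated game. The first player knows $Q$ and $\bx$, hence $\xi$, and answers $(\kappa\beta)^{-1}\xi_j$ for $j\in H$. The second player knows $g$, draws $\xi'\in\F_p^H$ with probability $|\widehat g(\xi')|^2$, and answers $(\kappa\beta)^{-1}\xi'$. By~\eqref{eq:Delta}, they win whenever $\xi'=\xi^H$. Averaging over $O$ and using~\eqref{eq:restrict}, we obtain
\[
\Delta^2\le\E\exp(-c_1\eta^3|H|)=\big(1-\gamma+\gamma\exp(-c_1\eta^3)\big)^m\le\exp(-\gamma c_1\eta^3m/2).
\]
The proposition now follows from the inequality in~\eqref{eq:Delta}.
\end{proof}

\begin{remark}\label{rem:two}
The choice of field matters. Over $\F_2$ every coset of $\F_2(1,1,1)$ has an axial representative, and $\tau_q(y)=y_1y_2+y_1y_3+y_2y_3$. For the zero table, every $F_Q$ is then a polynomial of degree at most two. So $\|e(F_Q)\|_{U^3}=1$ for every system, and Proposition~\ref{prop:uniform} fails.
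\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}

Let $s\ge1$ and $K=s^D$. A \emph{proof} is a family $(F^{\bu})_{\bu\in[s]^D}$ of $K$ tables. A \emph{view} consists of a tuple $Q$ of $m$ equations and of vectors $z_{i,u}\in V$, for $i\in[D]$ and $u\in[s]$. A proof \emph{passes} the view if
\begin{equation}\label{eq:test}
F^{\bu}_Q(z_{1,u_1}+\dots+z_{D,u_D})=0\qquad\text{for all }\bu=(u_1,\dots,u_D)\in[s]^D.
\end{equation}
Thus a view prescribes exactly one entry in each of the $K$ tables.

\begin{lemma}\label{lem:test}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If the system is $\frac1{2m}$-covered, there is a random proof that passes each fixed view with probability at least $\frac12p^{-Ds}$.
\item If the system is $\eta$-unsatisfiable, each fixed proof passes a uniformly random view with probability at most $p^{-K}+2\exp(-c\,\eta^3m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
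(a) Draw an assignment $w$ from the covering distribution, and draw independent uniform $\rho_{i,u}\in\F_p$. Let $F^{\bu}=F^w+\sum_i\rho_{i,u_i}$. With probability at least $1/2$, all equations of $Q$ are satisfied, and then $F^w_Q$ is linear by (T3). In that case~\eqref{eq:test} holds as soon as $\rho_{i,u}=-F^w_Q(z_{i,u})$ for all $i$ and $u$, which has probability $p^{-Ds}$.

(b) The probability of passing equals
\[
p^{-K}\sum_{\beta\in\F_p^{[s]^D}}\ \E_{Q,z}\ \prod_{\bu}e\big(\beta_{\bu}F^{\bu}_Q(z_{1,u_1}+\dots+z_{D,u_D})\big).
\]
The term $\beta=0$ contributes $p^{-K}$. For $\beta\ne0$, choose $\bu^*$ with $\beta_{\bu^*}\ne0$. Fix $Q$ and all $z_{i,u}$ with $u\ne u_i^*$. Each factor with $\bu\ne\bu^*$ is independent of at least one of the remaining vectors $z_{1,u_1^*},\dots,z_{D,u_D^*}$. By~\eqref{eq:vN}, the expectation has modulus at most $\E_Q\|e(\beta_{\bu^*}F^{\bu^*}_Q)\|_{U^D}$. Now apply Proposition~\ref{prop:uniform}.
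\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\varepsilon=2/D$ for an integer $D\ge3$. By padding $\varphi$, we may also assume that $N$ is large in terms of $D$ and $p$. Set
\[
\ell=\lceil\log\log N\rceil,\qquad s=2^{12\ell},\qquad K=s^D,\qquad m=s^{D+2},\qquad n=2^{K^2}.
\]
Then $(\log N)^{12}\le s\le(2\log N)^{12}$. So $n\ge N$, $n$ is quasi-polynomial in $N$, and
\[
L_\varepsilon(n)=2^{s^{D+4}}.
\]
Apply Proposition~\ref{prop:systems} with this $\ell$ and with $\delta=2^{-12(D+2)-1}$. For $\eta=16^{-\ell}$ we have
\[
\delta^\ell\le\frac1{2m},\qquad \eta^3m=sK,\qquad \log|\mathcal N|=O(\ell\log N)\le s.
\]
In particular, the bound in Lemma~\ref{lem:test}(b) is at most $2^{-K}$.

\smallskip
\noindent\textit{The graph.}
Each of the $n$ vertices of $G$ receives an independent, uniformly random list of $K$ views. A \emph{multiproof} is a list of $K$ proofs. It passes a vertex if its $j$-th proof passes the $j$-th view for every $j$. A multiproof has $P=K^2|\mathcal N|^m$ entries in total, and each vertex prescribes one entry in each of its $K^2$ tables. Join two vertices if they prescribe different values for the same entry. Then a set of vertices is stable if and only if some multiproof passes all of its members.

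The graph is constructed in quasi-polynomial time. Sampling with fair coins changes its distribution by at most $1/100$ in total variation.

\smallskip
\noindent\textit{Satisfiable formulas.}
Take $K$ independent copies of the random proof in Lemma~\ref{lem:test}(a). This multiproof passes each fixed vertex with probability at least
\[
\omega=(2p^{Ds})^{-K}\ge2^{-s^{D+2}}.
\]
Among $\lceil(1+\ln n)/\omega\rceil$ independent such multiproofs, the probability that none passes a given vertex is less than $1/n$. Hence some choice of them covers all vertices by stable sets. Whatever views were sampled,
\[
\chi(G)\le\lceil(1+\ln n)/\omega\rceil\le2^{s^{D+4}}.
\]

\smallskip
\noindent\textit{Unsatisfiable formulas.}
By Lemma~\ref{lem:test}(b), a fixed multiproof passes each vertex with probability at most $2^{-K^2}=1/n$, independently. Let $k=3pP$. The probability that it passes at least $k$ vertices is at most
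\[
\binom nkn^{-k}\le\frac1{k!}\le p^{-k}.
\]
There are $p^P$ multiproofs. So, except with probability $p^{P-k}\le3^{-8}$, we have $\alpha(G)<3pP$. Finally,
\[
\log(3pP)\le\log(3p)+2D\log s+s^{D+3}\le s^{D+4}.\qedhere
\]
\end{proof}

\subsection{Approximation algorithms and copositivity certificates}

We finish by deriving the two corollaries.

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
Apply Theorem~\ref{thm:main} with $\varepsilon'=2/D<\varepsilon$, and let $L=L_{\varepsilon'}(n)$. In the satisfiable case, $\alpha(G)\ge n/L$ and $\chi(G)\le L$. In the unsatisfiable case, with probability at least $9/10$, we have $\alpha(G)\le L$ and $\chi(G)\ge n/L$. For large $n$, the gap $n/L^2$ exceeds $n/L_\varepsilon(n)$. An approximation algorithm for either parameter therefore decides satisfiability in randomized quasi-polynomial time.

If the algorithm is deterministic, the answer ``unsatisfiable'' is never wrong. The answer ``satisfiable'' can be confirmed by constructing a satisfying assignment through self-reduction. This gives a zero-error algorithm.
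\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cert}]
It suffices to treat $\varepsilon=2/D$, since the statement becomes stronger as $\varepsilon$ decreases. Suppose that only finitely many graphs have the stated property. Given $\varphi$, pad it so that $n$ exceeds their sizes. Guess the random bits of the algorithm in Theorem~\ref{thm:main}, an integer $0\le t<n/L_\varepsilon(n)$, and a certificate for $t(I+A_G)-J$. Accept if the certificate is accepted.

If $\varphi$ is unsatisfiable, some choice of the random bits gives $\alpha(G)\le L_\varepsilon(n)$, and then a successful guess exists. If $\varphi$ is satisfiable, every choice gives $\alpha(G)>t$. By~\eqref{eq:cop} the matrix is then not copositive, so no certificate is accepted. Hence unsatisfiability is in $\mathrm{NTIME}(\qp)$.
\end{proof}

\begin{remark}
The constant in Theorem~\ref{thm:gowers} grows rapidly with $D$, and our argument does not reach $\varepsilon=0$. In particular, it leaves open whether the ratio $n/2^{C\sqrt{\log n}}$ is hard to achieve for some constant $C$.
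\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{ABSS} S.~Arora, L.~Babai, J.~Stern, and Z.~Sweedyk. The hardness of approximate optima in lattices, codes, and systems of linear equations. \emph{J. Comput. System Sci.}, 54, 1997.

\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy. Proof verification and the hardness of approximation problems. \emph{J. ACM}, 45, 1998.

\bibitem{AS} S.~Arora and S.~Safra. Probabilistic checking of proofs: a new characterization of NP. \emph{J. ACM}, 45, 1998.

\bibitem{BV} J.~Baek and L.~F. Vargas. Sum-of-squares certificates for copositive matrices via recursive identities: the de Klerk--Pasechnik conjecture and Hoffman--Pereira matrices. arXiv:2609.01010, 2026.

\bibitem{Chan} S.~O. Chan. Approximation resistance from pairwise-independent subgroups. \emph{J. ACM}, 63, 2016.

\bibitem{dKP} E.~de Klerk and D.~V. Pasechnik. Approximation of the stability number of a graph via copositive programming. \emph{SIAM J. Optim.}, 12, 2002.

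\bibitem{EH} L.~Engebretsen and J.~Holmerin. Towards optimal lower bounds for clique and chromatic number. \emph{Theoret. Comput. Sci.}, 299, 2003.

\bibitem{F97} U.~Feige. Randomized graph products, chromatic numbers, and the Lov\'asz $\vartheta$-function. \emph{Combinatorica}, 17, 1997.

\bibitem{F04} U.~Feige. Approximating maximum clique by removing subgraphs. \emph{SIAM J. Discrete Math.}, 18, 2004.

\bibitem{FGLSS} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{J. ACM}, 43, 1996.

\bibitem{FK} U.~Feige and J.~Kilian. Zero knowledge and the chromatic number. \emph{J. Comput. System Sci.}, 57, 1998.

\bibitem{Gow} W.~T. Gowers. A new proof of Szemer\'edi's theorem. \emph{Geom. Funct. Anal.}, 11, 2001.

\bibitem{GL} N.~Gvozdenovi\'c and M.~Laurent. Semidefinite bounds for the stability number of a graph via sums of squares of polynomials. \emph{Math. Program.}, 110, 2007.

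\bibitem{H99} J.~H\aa stad. Clique is hard to approximate within $n^{1-\varepsilon}$. \emph{Acta Math.}, 182, 1999.

\bibitem{H01} J.~H\aa stad. Some optimal inapproximability results. \emph{J. ACM}, 48, 2001.

\bibitem{HW} J.~H\aa stad and A.~Wigderson. Simple analysis of graph tests for linearity and PCP. \emph{Random Structures Algorithms}, 22, 2003.

\bibitem{Hol} T.~Holenstein. Parallel repetition: simplification and the no-signaling case. \emph{Theory Comput.}, 5, 2009.

\bibitem{K01} S.~Khot. Improved inapproximability results for MaxClique, chromatic number and approximate graph coloring. In \emph{Proc. FOCS}, 2001.

\bibitem{KMS} S.~Khot, D.~Minzer, and M.~Safra. On independent sets, 2-to-2 games, and Grassmann graphs. In \emph{Proc. STOC}, 2017.

\bibitem{KP} S.~Khot and A.~K. Ponnuswami. Better inapproximability results for MaxClique, chromatic number and Min-3Lin-Deletion. In \emph{Proc. ICALP}, 2006.

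\bibitem{Lov} S.~Lovett. Approximating independent sets using additive combinatorics. arXiv:2610.25047, 2026.

\bibitem{MS} T.~S. Motzkin and E.~G. Straus. Maxima for graphs and a new proof of a theorem of Tur\'an. \emph{Canad. J. Math.}, 17, 1965.

\bibitem{Par} P.~A. Parrilo. \emph{Structured Semidefinite Programs and Semialgebraic Geometry Methods in Robustness and Optimization}. PhD thesis, California Institute of Technology, 2000.

\bibitem{Pel} S.~Peluse. On the polynomial Szemer\'edi theorem in finite fields. \emph{Duke Math. J.}, 168, 2019.

\bibitem{Raz} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.}, 27, 1998.

\bibitem{ST00} A.~Samorodnitsky and L.~Trevisan. A PCP characterization of NP with optimal amortized query complexity. In \emph{Proc. STOC}, 2000.

\bibitem{ST09} A.~Samorodnitsky and L.~Trevisan. Gowers uniformity, influence of variables, and PCPs. \emph{SIAM J. Comput.}, 39, 2009.

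\bibitem{TV} T.~Tao and V.~Vu. \emph{Additive Combinatorics}. Cambridge University Press, 2006.

\bibitem{Tul} M.~Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. In \emph{Proc. STOC}, 2009.

\bibitem{Z96} D.~Zuckerman. On unapproximable versions of NP-complete problems. \emph{SIAM J. Comput.}, 25, 1996.

\bibitem{Z07} D.~Zuckerman. Linear degree extractors and the inapproximability of Max Clique and Chromatic Number. \emph{Theory Comput.}, 3, 2007.

\end{thebibliography}

\end{document}
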